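\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Semidefinite tensors and regularity in three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

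\begin{document}

\begin{abstract}
This paper concerns Lipschitz weak solutions, with Jacobian bounded away from zero, of the equilibrium equations of neo-Hookean and Mooney--Rivlin materials in dimension three and higher. For general polyconvex energies, Lipschitz weak solutions can be nowhere $C^1$. We prove that this cannot happen for these materials: every solution is smooth on an open dense set. For three-dimensional neo-Hookean materials we also prove that solutions of the energy-momentum equation are smooth everywhere, provided the ratio of the principal stretches stays uniformly below $\sqrt6$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge3$. Our subject is the regularity of Lipschitz weak solutions $u:\Omega\to\R^n$ of
\begin{equation}\label{EL}
\dv DW(Du)=0,
\end{equation}
for the stored energy
\begin{equation}\label{W}
W(F)=\frac a2|F|^2+\frac b2|\cof F|^2+h(\det F).
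\end{equation}
Throughout, $a,b\ge0$, $a+b>0$, and $h\in C^\infty(0,\infty)$ is convex. For $n=3$ this is the compressible \emph{Mooney--Rivlin} material, called \emph{neo-Hookean} if $b=0$. These are the standard models of rubber and the basic examples of polyconvex energies \cite{Ball77}. We also consider the \emph{energy-momentum} equation
\begin{equation}\label{EM}
\dv\big(W(Du)I-Du^TDW(Du)\big)=0,
\end{equation}
which comes from inner variations, and the equations of the incompressible material,
\begin{equation}\label{INC}
\dv\big(DW(Du)+p\cof Du\big)=0,\qquad \det Du=1,
\end{equation}
in which we take $h=0$ and the multiplier $p$ is an unknown. A Lipschitz minimizer of $\int W(Du)$ with Jacobian bounded away from zero solves both \eqref{EL} and \eqref{EM}.

Solutions of class $C^1$ with positive Jacobian are smooth by elliptic theory, but for Lipschitz solutions ellipticity alone gives nothing. S.~M\"uller and V.~\v Sver\'ak \cite{MS} found a strongly quasiconvex energy with Lipschitz critical points that are $C^1$ on no open set, and L.~Sz\'ekelyhidi \cite{Sz} found a polyconvex one; see \cite{MaS} for higher dimensions. This is in contrast with the partial regularity of minimizers \cite{Ev}. The integrands in these examples are built around a $T_N$ configuration, and one would like to know whether the same pathology occurs for the energies used in mechanics. We refer to \cite{Ball02,KMS} for the background. In \cite{GT24}, A.~Guerra and R.~Tione state as an open problem whether structural assumptions on the energy, or stationarity, restore regularity.

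The known positive results are surveyed in \cite[Section 1.1]{GT26}. For weak solutions they cover the area functional in two variables \cite{HMT} and, in a degenerate form, energies depending only on the determinant \cite{GT24}. For stationary points they cover the area and its small perturbations \cite{All,DRT}, and planar conformally invariant energies \cite{GT26}. For the planar neo-Hookean energy, P.~Bauman, N.~Owen and D.~Phillips \cite{BOP} proved maximum principles and a priori estimates for solutions that are already smooth. We know of no regularity result for \eqref{EL}--\eqref{W} in dimension three that assumes neither minimality nor some smallness or additional smoothness.\footnote{The theory of quasimonotone systems \cite{Ham} does not apply. If $x+\varphi$ is a small volume-preserving twist and $h(t)=k(t-1)^2$ with $k$ large, the energy of $x+s\varphi$ is not increasing in $s\in[0,1]$.}

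Our argument resembles the way in which C.~J.~P.~Johansson and R.~Tione \cite{JT}, building on \cite{DDKT}, exclude $T_5$ configurations for a hyperbolic system; see \cite{Kr} for the extension to all $N$. They trade the convexity of the constitutive function for a sign condition on a weighted sum attached to each point of the configuration. They rewrite this sum through semidefinite matrices, and then select a point at which the sign is wrong. Like them, we use convexity to force a sign. To each state of the material we attach a symmetric tensor $P$ with $\dv\dv P=0$, which is positive semidefinite if the selected state is the most compressed one. This excludes $T_N$ configurations for every $N$.

The absence of $T_N$ configurations is not yet a regularity statement, and for regularity we use an integral estimate. This is the dual form of Aleksandrov's maximum principle, compare \cite{FS,Ser,GRS}. It shows that the set on which the equation fails to be monotone is much smaller than the excess. Working near a point where a scalar quantity is almost minimal is an idea of W.~K.~Allard \cite{All}, and one-sided bounds on the pressure were exploited for the Navier--Stokes equations in \cite{SS}. Our results are the following.

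\begin{theorem}\label{t1}
Let $W$ be as in \eqref{W}, and let $u$ be Lipschitz with $\essinf\det Du>0$. If $u$ is a weak solution of \eqref{EL}, or of \eqref{EM}, then $u$ is smooth on an open dense subset of $\Omega$.
\end{theorem}

\begin{theorem}\label{t2}
Let $u$ be Lipschitz and let $p\in L^1_{\rm loc}(\Omega)$ be bounded from below. If $(u,p)$ is a weak solution of \eqref{INC}, then $u$ and $p$ are smooth on an open dense subset of $\Omega$.
\end{theorem}

Thus the phenomenon of \cite{MS,Sz} does not occur for these materials, however large the strain. We do not know whether the singular set has measure zero in general. We can show that it is empty in the following case. Denote by $\lambda_{\min}$ and $\lambda_{\max}$ the smallest and largest singular value of a matrix.

\begin{theorem}\label{t3}
Let $n=3$ and $b=0$, and let $u$ be a Lipschitz weak solution of \eqref{EM} with $\essinf\det Du>0$. If
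\begin{equation}\label{ratio}
\esssup\frac{\lambda_{\max}(Du)}{\lambda_{\min}(Du)}<\sqrt6,
\end{equation}
then $u$ is smooth in $\Omega$. If $h=0$, then \eqref{ratio} is not needed and $u$ is harmonic.
\end{theorem}

Theorem \ref{t3} applies in particular to minimizers in this class. Condition \eqref{ratio} restricts neither rotations nor changes of volume, and it allows a volume-preserving uniaxial extension by $80\%$. The last assertion is a three-dimensional counterpart, for Lipschitz maps with Jacobian bounded below, of the theorem of \cite{IKO} on planar homeomorphisms with holomorphic Hopf differential.

In Section \ref{s2} we write the three equations as a single system. In Section \ref{s3} we prove two algebraic inequalities on its constitutive set and derive from them an $\eps$-regularity statement. Section \ref{s4} contains the proofs of the three theorems.

\subsection{Notation}
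We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean product and norm of matrices, and $GL^+$ for the matrices with positive determinant. The cofactor matrix satisfies $(\cof E)E^T=(\det E)I$. Divergence and curl act on rows, and inequalities between symmetric matrices are meant in the sense of quadratic forms. We denote by $\varrho(G)$ the distance of $G$ from the matrices of rank at most one. Then $\varrho(G)^2=|G|^2-\lambda_{\max}(G)^2$, so that
\begin{equation}\label{rho}
|G|^2I-G^TG\ge\varrho(G)^2I,
\end{equation}
and every $2\times2$ minor of $G$ is $O(|G|\varrho(G))$. The mean of $f$ on a ball $B$ is $f_B$ or $\fint_Bf$.

\section{Preliminaries on the constitutive set}\label{s2}

Fix $\alpha,\beta\ge0$ with $\alpha+\beta>0$. For pairs of matrices $M=(E,H)$ and $M'=(E',H')$ set
\[
[M,M']=\beta\langle E,E'\rangle+\alpha\langle H,H'\rangle,\qquad
\B(M,M')=\alpha H^TH'+\beta\big(\langle E,E'\rangle I-E'^TE\big).
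\]
Note that $\B(M,M')^T=\B(M',M)$. If $M_0$ is constant and $w$ is Lipschitz, then
\begin{equation}\label{null}
\dv\B\big(M_0,(Dw,\cof Dw)\big)=0.
\end{equation}
This follows from $\dv\cof Dw=0$ for the first term and from $\curl Dw=0$ for the second.

A \emph{state} is a pair $X=(E,p)\in GL^+\times\R$. With it we associate $j=\det E$, $M=(E,\cof E)$ and the stress
\[
\sigma(X)=pI+d\,\B(M,M).
\]
The coefficient $d$, a smooth hypersurface $K\subset GL^+\times\R$, and a function $\zeta$, which we call the \emph{level}, are given by one of the following three laws:
\[
\begin{array}{llll}
\text{(A)} & K=\{p=h'(1/j)\}, & d=1/j,\quad & \zeta=1/j;\\[2pt]
\text{(B)} & K=\{j=1\}, & d=1, & \zeta=p;\\[2pt]
\text{(C)} & K=\{p=-\tfrac12[M,M]-g(j)\},\quad & d=1, & \zeta=p.
\end{array}
\]
Here $g(j)=jh'(j)-h(j)$, which is nondecreasing. In each case, $p$ and $d$ are nondecreasing functions of $\zeta$ on $K$. We put $K_R=\{X\in K:|E|+|E^{-1}|\le R\}$.

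\begin{definition}
A \emph{solution} on an open set is a map $X=(Dw,p)$, with $w$ locally Lipschitz and $p\in L^2_{\rm loc}$, such that $X\in K_R$ a.e.\ and $\dv\sigma(X)=0$.
\end{definition}

From now on $R$ is fixed. The positive constants $c,C$ depend only on $n,\alpha,\beta,h,R$.

\begin{remark}\label{r:p}
For every solution on a ball $B$ and every $(E_0,p_0)\in K_{3R}$,
\begin{equation}\label{necas}
\int_B|p-p_B|^2\le C\int_B|E-E_0|^2.
\end{equation}
In cases (A) and (C), $p$ is a smooth function of $E$. In case (B) we have $\nabla p=\dv(\B(M_0,M_0)-\B(M,M))$, and \eqref{necas} is Ne\v cas' inequality. The latter also shows that $p\in L^1_{\rm loc}$ implies $p\in L^2_{\rm loc}$.
\end{remark}

\begin{proposition}\label{p:red}
Let $u$ be Lipschitz with $\essinf\det Du>0$, and let $R$ be large enough.
\begin{enumerate}
\item[(i)] If $u$ solves \eqref{EM}, then $w=u$ gives a solution of type (C), with $(\alpha,\beta)=(b,a)$.
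\item[(ii)] If $u$ is bi-Lipschitz and solves \eqref{EL}, respectively \eqref{INC}, then $w=u^{-1}$ gives a solution of type (A), respectively (B), with $(\alpha,\beta)=(a,b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $J=\det F$ and $|\cof F|^2=J^2|F^{-1}|^2$. Then
\[
DW(F)=aF+bJ^2\big(|F^{-1}|^2F^{-T}-F^{-T}F^{-1}F^{-T}\big)+Jh'(J)F^{-T}.
\]
With $H=\cof F$ this gives
\[
WI-F^TDW=-\Big(\frac a2|F|^2+\frac b2|H|^2+g(J)\Big)I+bH^TH+a(|F|^2I-F^TF),
\]
which is (i). With $E=F^{-1}$ and $H=\cof E=F^T/J$ it gives instead
\[
J^{-1}DW(F)F^T=h'(J)I+J\big(aH^TH+b(|E|^2I-E^TE)\big).
\]
Testing \eqref{EL} with $\varphi\circ u$ and changing variables, we see that this tensor is divergence-free on $u(\Omega)$. The computation for \eqref{INC} is the same, with $p\circ u^{-1}$ in place of $h'(J)$.
\end{proof}

\section{Inequalities in $K$}\label{s3}

In this section we compare a state $X\in K_{3R}$ with a \emph{base state} $X_0\in K_{3R}$. Quantities evaluated at $X_0$ carry the index $0$, and we set
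\[
G=E-E_0,\qquad s=\zeta-\zeta_0,\qquad \omega=|s|+\beta\varrho(G).
\]
The first inequality will allow us to bound $\omega$. The second says that the system is monotone where $\omega$ is small.

\subsection{General pairs of states}

For small $\delta\ge0$, let $p_*$ and $d_*$ be the values of $p$ and $d$ at the level $\zeta_0-\delta$, and define the symmetric matrix
\begin{equation}\label{P}
P_\delta=\sigma-p_*I-d_*\big(\B(M_0,M)+\B(M,M_0)-\B(M_0,M_0)\big).
\end{equation}
We abbreviate $P=P_0$.

\begin{lemma}\label{l:P}
Along every solution, $\dv\dv P_\delta=0$. If $s\ge-\delta$, then
\begin{equation}\label{Pbounds}
P_\delta\ge c\big(s+\delta+\beta\varrho(G)^2\big)I,\qquad |P_\delta|\le C(\delta+|s|+|G|^2).
\end{equation}
Moreover, there is a matrix $cI\le A_0\le CI$, depending only on $X_0$, such that for every value of $s$
\begin{equation}\label{Plin}
|P-sA_0|\le C|G|^2.
\end{equation}
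\end{lemma}

\begin{proof}
The first claim follows from \eqref{null}, because $\dv\dv$ is unchanged by transposition. By bilinearity,
\[
P_\delta=(p-p_*)I+(d-d_*)\B(M,M)+d_*\B(M-M_0,M-M_0).
\]
If $s\ge-\delta$, then $p-p_*$ and $d-d_*$ lie between $0$ and $C(s+\delta)$, and one of them equals $s+\delta$. By \eqref{rho}, $\B(M,M)\ge cI$ and $\B(M-M_0,M-M_0)\ge\beta\varrho(G)^2I$. This proves \eqref{Pbounds}. In cases (B) and (C), \eqref{Plin} holds with $A_0=I$. In case (A) we have $|s|\le C|G|$, so it holds with $A_0=h''(\zeta_0)I+\B(M_0,M_0)$.
\end{proof}

Next, define
\begin{equation}\label{tau}
\tau=\sigma-p_0I-d_0\B(M_0,M)=(p-p_0)I+\B(dM-d_0M_0,M),\qquad L=-E_0^{-1}G.
\end{equation}
Both vanish at $X_0$. Along a solution, $\dv\tau=0$ by \eqref{null}, and $L$ is a gradient.

\begin{lemma}\label{l:mon}
There are $\kappa,\Lambda>0$, depending only on $n,\alpha,\beta,h,R$, such that
\[
\langle\tau,L\rangle\ge\kappa|G|^2-C\omega\,\mathbf 1_{\{\omega>\Lambda\}}.
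\]
\end{lemma}

\begin{proof}
Let $t=j/j_0$ and $H=\cof E$. Since $E=E_0(I-L)$, we have $t=\det(I-L)$. The entries of $L^2-(\tr L)L$ are sums of $2\times2$ minors of $L$. Hence
\[
\tr L=1-t+O(|G|\varrho(G)),\qquad L^2-(\tr L)L=O(|G|\varrho(G)).
\]
It follows that
\begin{align*}
HL^T&=H-HE^TE_0^{-T}=H-tH_0,\\
E\big((\tr L)I-L\big)&=(\tr L)E_0+G+E_0\big(L^2-(\tr L)L\big)=E-tE_0+O(|G|\varrho(G)).
\end{align*}
For any pair $(U,V)$ we have
\[
\langle\B((U,V),M),L\rangle=\alpha\langle V,HL^T\rangle+\beta\langle U,E((\tr L)I-L)\rangle.
\]
We apply this to $dM-d_0M_0=O(|G|)$. As $|p-p_0|\le C|s|$, we find
\begin{equation}\label{main}
\langle\tau,L\rangle=(p-p_0)(1-t)+[dM-d_0M_0,M-tM_0]+O(\omega|G|^2).
\end{equation}
Write $\|M\|^2=[M,M]$. The first two terms on the right of \eqref{main} add up to
\[
\begin{array}{ll}
\big(h'(1/j)-h'(1/j_0)\big)(1-t)+j\,\|M/j-M_0/j_0\|^2\quad&\text{in case (A)},\\[3pt]
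\|M-M_0\|^2&\text{in case (B)},\\[3pt]
\big(g(j)-g(j_0)\big)(t-1)+\frac{1+t}2\|M-M_0\|^2&\text{in case (C)}.
\end{array}
\]
The terms containing $h'$ and $g$ are nonnegative by the convexity of $h$. The maps sending $E$ to $\cof E$, to $E/j$ and to $\cof E/j$ are diffeomorphisms of $GL^+$, hence bi-Lipschitz on compact sets. Therefore $\langle\tau,L\rangle\ge(2\kappa-C\omega)|G|^2$ for some $\kappa>0$. Since $G$ is bounded, the lemma follows.
\end{proof}

Let $M(t)$ be the pair associated with $E+tv\otimes\xi$. Then $M(t)$ is affine in $t$, and $\cof(E+tv\otimes\xi)\xi$ does not depend on $t$. The definition of $\B$ thus gives
\begin{equation}\label{leg}
\B(M_0,\dot M)\xi=0.
\end{equation}

\begin{corollary}\label{c:ell}
The system $\curl E=0$, $\dv\sigma=0$ is elliptic on $K$: if $\xi\neq0$, $V=(v\otimes\xi,q)$ is tangent to $K$ at $X_0$, and $(D\sigma(X_0)V)\xi=0$, then $V=0$. In particular, continuous solutions are smooth.
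\end{corollary}

\begin{proof}
Differentiate along a curve in $K$ through $X_0$ with velocity $V$. By \eqref{leg}, $\dot\tau\xi=0$, while $\dot L=-E_0^{-1}v\otimes\xi$. Lemma \ref{l:mon} gives $\kappa|v\otimes\xi|^2\le\langle\dot\tau,\dot L\rangle=0$. Hence $v=0$, and then $q\xi=0$.

The last assertion is standard. In a chart of $K$ the system reads $\sum_i\partial_if_i(Z)=0$, and its linearization $\mathcal L$ at a given point has injective symbol. Thus $\|\varphi\|_{L^r}\le C_r\|\mathcal L\varphi\|_{W^{-1,r}}+C_r\|\varphi\|_{W^{-1,r}}$ for $1<r<\infty$. Applying this to localized difference quotients, on balls where $Z$ has small oscillation, gives $Z\in W^{k,r}_{\rm loc}$ for all $k$ and $r$ by induction on $k$.
\end{proof}

The next proposition is not needed later, but it shows the mechanism in its simplest form. We say that distinct states $X_1,\dots,X_N$, $N\ge2$, form a \emph{$T_N$ configuration} if the pairs $Z_l=(E_l,\sigma(X_l))$ can be written as
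\[
Z_l=Q_l+k_lD_l,\qquad Q_{l+1}=Q_l+D_l,\qquad Q_{N+1}=Q_1,
\]
where $k_l>1$ and $D_l=(v_l\otimes\xi_l,S_l)$, with $|\xi_l|=1$ and $S_l\xi_l=0$.

\begin{proposition}
The set $K$ contains no $T_N$ configuration.
\end{proposition}

\begin{proof}
Suppose it does, and choose as base state an $X_i$ of least level. Let $f$ be affine on each line $Q_l+\R D_l$. Then $f(Q_{l+1})=k_l^{-1}f(Z_l)+(1-k_l^{-1})f(Q_l)$. Going once around the cycle gives $f(Q_i)=\sum_lt_lf(Z_l)$, with weights $t_l>0$ independent of $f$, as in \cite[Lemma 3.7]{JT}.

Regard $P$, $\tau$ and $L$ as functions of $(E,\sigma)$. By \eqref{leg}, both $\xi_i\cdot P\xi_i$ and $\langle\tau,L\rangle$ are affine on every line and vanish on the $i$-th one. Hence
\[
\sum_lt_l\,\xi_i\cdot P(X_l)\xi_i=0,\qquad\sum_lt_l\langle\tau(X_l),L(X_l)\rangle=0.
\]
By the first identity and Lemma \ref{l:P}, $\omega(X_l)=0$ for all $l$. By the second and Lemma \ref{l:mon}, all the $X_l$ coincide, a contradiction.
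\end{proof}

\subsection{Properties of solutions near their lowest level}

We now pass from finite sums to integrals. Put $\gamma=\frac1{2(n-1)}$, so that $\frac n{n-1}=1+2\gamma$. We need the following known estimate, whose short proof is given at the end of the section.

\begin{lemma}\label{l:ABP}
Let $S\in L^1(B_{2r})$ be a symmetric matrix field with $\dv\dv S=0$ and $S\ge mI$ for a function $m\ge0$. Then
\[
\fint_{B_r}m^{1+2\gamma}\le C\Big(\fint_{B_{2r}}|S|\Big)^{1+2\gamma}.
\]
\end{lemma}

\begin{lemma}\label{l:bad}
There is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let $X$ be a solution in $B_1$ with $\zeta\ge\zeta_0-\delta$ a.e.\ and $\int_{B_1}|X-X_0|^2\le\delta^4$. Then
\[
\int_{B_{1/4}\cap\{\omega>\Lambda\}}\omega\le C\delta^\gamma\int_{B_1}|G|^2.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:P}, $\langle A_0,D^2s\rangle=\dv\dv Q$ in $B_1$, with $|Q|\le C|G|^2$. Extend $Q$ by zero. Since $G$ is bounded, the Calder\'on--Zygmund inequality gives a decomposition $s=s_1+s_2$ with
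\[
\int|s_1|^{1+\gamma}\le C\int_{B_1}|G|^2\le C\delta^4,\qquad\langle A_0,D^2s_2\rangle=0\ \text{ in }B_1.
\]
Both $s$ and $s_1$ have norm at most $C\delta^2$ in $L^1(B_1)$. Hence $|s_2|\le C\delta^2\le\delta$ in $B_{1/2}$. Set $f=|s_1|+|G|^2$ and $m=s+\delta+\beta\varrho(G)^2\ge0$. Then
\begin{equation}\label{f}
\int_{B_1}f^{1+\gamma}\le C\int_{B_1}|G|^2,\qquad\int_{B_1}f\le C\delta^2,
\end{equation}
and in $B_{1/2}$ we have
\[
P_\delta\ge cmI,\qquad|P_\delta|\le C(\delta+f),\qquad\omega\le\delta+f+\beta\sqrt f,\qquad\omega\le\delta+m+\sqrt{\beta m}.
\]
Let $\mathcal E=B_{1/4}\cap\{\omega>\Lambda\}$. If $\delta_0$ is small, the last two inequalities show that on $\mathcal E$ we have $f>\delta$ and $m\ge c$, and consequently $\omega\le Cm^{1+2\gamma}$.

For a Lebesgue point $y\in\mathcal E$ of $f$, let $r_y$ be the largest $r\le1/4$ such that $\fint_{B_r(y)}f\ge\delta$. By \eqref{f}, $r_y^n\le C\delta$, so $10r_y\le1/4$ if $\delta_0$ is small. By Vitali's lemma, there are disjoint balls $B^i$ among the $B_{r_y}(y)$ such that the balls $5B^i$ cover almost all of $\mathcal E$. We have $10B^i\subset B_{1/2}$, and $\fint_{10B^i}f\le\delta$ by maximality. Lemma \ref{l:ABP} applied to $P_\delta$, followed by Jensen's inequality on $B^i$, yields
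\[
\int_{5B^i}m^{1+2\gamma}\le C\delta^{1+2\gamma}|B^i|\le C\delta^\gamma\int_{B^i}f^{1+\gamma}.
\]
We conclude by summing over $i$ and using \eqref{f}.
\end{proof}

The factor $\delta^\gamma$ is small by an amount that does not depend on the size of the excess. This is what allows the usual iteration.

\begin{proposition}\label{p:eps}
There is $\eps>0$ with the following property. Let $X_0\in K_R$, and let $X$ be a solution in $B_1$ with
\[
\zeta\ge\zeta_0-\eps\ \text{ a.e.},\qquad\fint_{B_1}|X-X_0|^2\le\eps^2.
\]
Then $X$ is smooth in $B_{1/2}$, and $\|X-X_0\|_{C^{0,1/2}(B_{1/2})}\le C\eps$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that there are $\theta\in(0,1/8)$ and $\delta,\eps_1>0$ such that the following holds. If $X$ is a solution in $B_1$, $Y\in K_{2R}$, $\zeta(X)\ge\zeta(Y)-\delta$ a.e., and $\lambda^2:=\fint_{B_1}|X-Y|^2\le\eps_1^2$, then
\begin{equation}\label{decay}
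\fint_{B_\theta}|X-Y'|^2\le\theta\lambda^2\quad\text{for some }Y'\in K.
\end{equation}

Fix $\theta$ and $\delta\le\delta_0/2$, to be chosen below; the constants in this step do not depend on them. If no $\eps_1$ works, there are counterexamples $X_k,Y_k$ with $0<\lambda_k\to0$. In case (B) we may add a constant to $p$. So in all cases we can assume that $Y_k\to Y$ and that
\[
\lambda_k^{-1}(X_k-Y_k)\rightharpoonup V=(Dv,q)\quad\text{in }L^2(B_1).
\]
Taylor's formula gives
\[
\dist(X_k-Y_k,T_{Y_k}K)+|\sigma(X_k)-\sigma(Y_k)-D\sigma(Y_k)(X_k-Y_k)|\le C|X_k-Y_k|^2.
\]
This also holds in case (B), where $p$ may be unbounded, since there $K$ is a cylinder and $\sigma-pI$ does not depend on $p$. Thus $V\in T_YK$ a.e.\ and $\dv(D\sigma(Y)V)=0$. By Corollary \ref{c:ell}, $V$ solves an elliptic system with constant coefficients, so $|V|+|DV|\le C$ in $B_{1/2}$.

Choose $Y_k'=(E_k',p_k')\in K$ with $\lambda_k^{-1}(Y_k'-Y_k)\to V(0)$, and form $G_k,\tau_k,L_k$ from $X_k$ with the base state $Y_k'$. The fields $\tau_k/\lambda_k$ and $L_k/\lambda_k$ are bounded in $L^2$. By Taylor's formula again, their weak limits $\bar\tau$ and $\bar L$ are linear functions of $V-V(0)$. Hence $|\bar\tau(y)|+|\bar L(y)|\le C|y|$ in $B_{1/2}$. Let $\eta\in C_c^\infty(B_{2\theta})$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B_\theta$. The div-curl lemma gives
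\[
\lim_k\lambda_k^{-2}\int\eta\langle\tau_k,L_k\rangle=\int\eta\langle\bar\tau,\bar L\rangle\le C\theta^{n+2}.
\]
For large $k$, Lemma \ref{l:bad} applies with the base state $Y_k'$ and with $2\delta$ in place of $\delta$. Combining it with Lemma \ref{l:mon}, we get
\[
\limsup_k\lambda_k^{-2}\int_{B_\theta}|G_k|^2\le C\theta^{n+2}+C\delta^\gamma.
\]
By \eqref{necas}, the same bound holds for $p_k-(p_k)_{B_\theta}$ in place of $G_k$. Moreover,
\[
\lambda_k^{-1}\big((p_k)_{B_\theta}-p_k'\big)\to q_{B_\theta}-q(0)=O(\theta).
\]
Altogether,
\[
\limsup_k\lambda_k^{-2}\fint_{B_\theta}|X_k-Y_k'|^2\le C(\theta^2+\theta^{-n}\delta^\gamma).
\]
We choose first $\theta$ and then $\delta$ so that the right-hand side is less than $\theta$. This contradiction proves the claim.

\emph{Step 2.} With $\theta$ now fixed, \eqref{decay} implies $|Y'-Y|\le C\lambda$. For $y\in B_{1/2}$, apply Step 1 successively on the balls $B_{\theta^i/2}(y)$, starting from $Y=X_0$. By induction, the $i$-th excess is at most $C\theta^i\eps^2$, and all the base states lie within $C\eps$ of $X_0$. For small $\eps$ they therefore belong to $K_{2R}$ and have level at most $\zeta_0-\eps+\delta$, so the induction continues. Campanato's criterion gives the H\"older estimate, and Corollary \ref{c:ell} gives smoothness.
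\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ABP}]
By scaling, let $r=1$. Given a positive $\psi\in C^\infty(\overline B_2)$, by \cite{CNS} there is a convex $\varphi\in C^\infty(\overline B_2)$ with $\det D^2\varphi=\psi^n$ and $\varphi=0$ on $\partial B_2$. Aleksandrov's estimate and convexity give $|\varphi|+|D\varphi|\le C\|\psi\|_{L^n}$ in $B_{3/2}$. By the arithmetic-geometric mean inequality, $\langle S,D^2\varphi\rangle\ge m\Delta\varphi\ge nm\psi$. Test the equation with $\eta\varphi$, where $0\le\eta\in C_c^\infty(B_{3/2})$ equals $1$ on $B_1$. We obtain
\[
n\int_{B_1}m\psi\le-\int\langle S,2D\eta\otimes D\varphi+\varphi D^2\eta\rangle\le C\|\psi\|_{L^n}\|S\|_{L^1},
\]
and the lemma follows by duality.
\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}\label{s4}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Let $X$ be a solution on a ball $B$ such that $t=\essinf_B\zeta>-\infty$. The set $\{\zeta<t+\eps\}$ has positive measure. It therefore contains an $L^2$-Lebesgue point $y$ of $X$ with $X_0:=X(y)\in K_R$. After rescaling, Proposition \ref{p:eps} applies on a small ball around $y$. Hence $X$ is smooth on some ball contained in $B$.

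For \eqref{EM} the conclusion now follows from Proposition \ref{p:red}(i). In the remaining cases we use that a Lipschitz map with Jacobian bounded away from zero is quasiregular and has bounded length distortion. Its branch set is closed with empty interior, and away from this set the map is locally bi-Lipschitz \cite{MV,Ric}. So every ball in $\Omega$ contains a ball $B'$ on which Proposition \ref{p:red}(ii) applies. The level is bounded from below by assumption. Thus $u^{-1}$, and in the incompressible case $p\circ u^{-1}$, are smooth on an open subset of $u(B')$. The inverse function theorem concludes the proof.
\end{proof}

We turn to Theorem \ref{t3}. After dividing $W$ by $a$, we are in case (C) with $n=3$, $\alpha=0$ and $\beta=1$. Let $K'$ be the compact set of states in $K_R$ with $\lambda_{\max}(E)\le\Gamma\lambda_{\min}(E)$, where $\Gamma<\sqrt6$ is fixed. If $h=0$, let $K'=K_R$. Constants may now depend on $\Gamma$. We need a minimum principle for smooth solutions, whose planar model is in \cite{BOP}, and a unique continuation property for weak limits.

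\begin{lemma}\label{l:min}
Let $X$ be a smooth solution on a ball, with values in $K'$. If $p$ attains its minimum at an interior point, then $X$ is constant.
\end{lemma}

\begin{proof}
Let $z=-p$. The equation $\dv\sigma=0$ and its divergence read
\begin{equation}\label{z}
\partial_iz=\sum_l\partial_lw\cdot\partial_{il}w-\partial_iw\cdot\Delta w,\qquad\Delta z=|D^2w|^2-|\Delta w|^2.
\end{equation}
Since $z=\frac12|Dw|^2+g(j)$, the first identity is equivalent to
\begin{equation}\label{ELw}
\Delta w=-h''(j)(\cof Dw)\nabla j.
\end{equation}
Fix a point, and rotate the domain and the target so that $Dw=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ there, with $\lambda_i>0$. For $i=2,3$ put
\[
k_i=\frac{\lambda_i}{\lambda_1},\quad A=\partial_{11}w^1,\quad U_i=\partial_{ii}w^1,\quad Z_i=\partial_{1i}w^i,\quad U=U_2+U_3,\quad e=\frac{Z_2}{k_2}+\frac{Z_3}{k_3}.
\]
Then $\Delta z$ is the sum of
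\[
q_1=A^2+U_2^2+U_3^2+2|Z|^2-(A+U)^2,
\]
of the two expressions $q_2,q_3$ obtained by permuting the indices cyclically, and of the three terms $2(\partial_{23}w^1)^2$, $2(\partial_{31}w^2)^2$, $2(\partial_{12}w^3)^2$.

The first components of \eqref{z} and \eqref{ELw} are
\[
U=k\cdot Z-\frac{\partial_1z}{\lambda_1},\qquad A+U=-\frac{j^2h''(j)}{\lambda_1^2}(A+e).
\]
The second means that $A=-(1-\vartheta)U-\vartheta e$ for some $\vartheta\in[0,1]$, with $\vartheta=0$ if $h=0$. Therefore
\[
q_1=\tfrac12(U_2-U_3)^2+(1-\vartheta)\big(2|Z|^2+\tfrac32U^2\big)+\vartheta\big(2|Z|^2-\tfrac12U^2+2eU\big).
\]
If we replace $U$ by $k\cdot Z$, the last bracket becomes a quadratic form in $Z$. Its diagonal entries are $4-k_i^2/2$, its off-diagonal entry is $k_2/k_3+k_3/k_2-k_2k_3/2$, and its determinant is
\[
16-(\lambda_2^2+\lambda_3^2)(\lambda_1^{-2}+\lambda_2^{-2}+\lambda_3^{-2}).
\]
Suppose $h\neq0$, and let $m_1\le m_2\le m_3$ be the numbers $\lambda_i^2$ in increasing order. The product above is at most $(m_2+m_3)(m_1^{-1}+m_2^{-1}+m_3^{-1})$. This is convex in $m_2$, and at both $m_2=m_1$ and $m_2=m_3$ it is at most $2\Gamma^2+4<16$. So the form is uniformly positive definite.

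For every $h$, Young's inequality now gives $q_1\ge c((U_2-U_3)^2+|Z|^2)-C|\partial_1z|^2$. We also have $|A|+|U|\le C(|Z|+|\partial_1z|)$. Treating $q_2$ and $q_3$ in the same way, we arrive at
\[
\Delta z+C|\nabla z|^2\ge c|D^2w|^2.
\]
By the strong maximum principle $z$ is constant, and then $D^2w=0$.
\end{proof}

Fix $X_0\in K'$. For an open set $D$, let $\mathcal Y(D)$ be the set of Young measures $(\nu_y)_{y\in D}$ generated by solutions $X_k$ with values in $K'$ and with $\essinf p_k\ge p_0-o(1)$. We only require the domains of the $X_k$ to contain eventually each compact subset of $D$. These classes are invariant under translations and dilations. By a diagonal argument they are also closed under weak-$*$ limits, including limits on expanding domains. A bar will denote the average with respect to $\nu_y$, and we set $\mu=\overline{|X-X_0|^2}$. We have
\begin{equation}\label{limit}
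0\le\bar P\le CI,\qquad\dv\dv\bar P=0,\qquad\dv\bar\tau=0,\qquad\overline{\langle\tau,L\rangle}=\langle\bar\tau,\bar L\rangle,
\end{equation}
the last identity by the div-curl lemma.

\begin{lemma}\label{l:uc}
Let $D$ be connected and $\nu\in\mathcal Y(D)$. If $\mu=0$ a.e.\ on some ball, then $\mu=0$ a.e.\ in $D$.
\end{lemma}

\begin{proof}
For any such Young measure, let $O$ be the largest open set on which $\mu=0$ a.e. We first observe that
\begin{equation}\label{density}
\fint_{B_r(y)}\mu\ge\eps^2\qquad\text{whenever }y\in\partial O\text{ and }B_r(y)\Subset D.
\end{equation}
Otherwise, by Proposition \ref{p:eps}, a subsequence of $X_k$ converges uniformly on $B_{r/2}(y)$ to a solution, which is smooth by Corollary \ref{c:ell}. This solution satisfies $p\ge p_0$ and equals $X_0$ on an open set. By Lemma \ref{l:min} it is constant, so $y\in O$, which is absurd.

Suppose that $O\neq D$. Then some ball contained in $O$ touches $\partial O$ at a point of $D$. Blow up at this point. In suitable orthonormal coordinates, we obtain an element of $\mathcal Y(\R^3)$ with
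\begin{equation}\label{half}
\mu=0\quad\text{on }\{y_3<0\},
\end{equation}
and with $\fint_{B_1}\mu\ge\eps^2$ by \eqref{density}. To reach a contradiction, we show that every element of $\mathcal Y(\R^3)$ satisfying \eqref{half} has $\mu=0$ on $\{y_3<1\}$.

\emph{Step 1: if \eqref{half} holds and $\bar P_{33}=0$ on $\{y_3<l\}$, then $\mu=0$ there.} We have $P_{33}=p-p_0+|Ge_1|^2+|Ge_2|^2$. So for $y_3<l$ the measure $\nu_y$ is concentrated on states with $p=p_0$ and $G=v\otimes e_3$, and these have $\omega=0$. Since $\bar G$ is a gradient, $\bar v$ depends only on $y_3$. With $\psi=E_0^T\bar v$, \eqref{tau} gives
\[
\bar\tau=(\psi_3+\mu)I-\psi\otimes e_3-\mu\,e_3\otimes e_3.
\]
The first two rows of $\dv\bar\tau=0$ say that $\partial_i\mu=\psi_i'(y_3)$ for $i=1,2$. As $\mu$ is bounded, this forces $\psi_i'=0$, and then $\psi_1=\psi_2=0$ by \eqref{half}. Thus $\bar\tau e_3=0$. Lemma \ref{l:mon} and \eqref{limit} now give $\kappa\mu\le\langle\bar\tau,\bar L\rangle=0$.

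\emph{Step 2: $\bar P_{33}$ is integrable on $\{y_3<2\}$.} Let $\chi=\chi(y_1,y_2)$ be a standard cutoff function equal to $1$ on the disc of radius $r$. By \eqref{half} and the boundedness of $\bar P$, we may test $\dv\dv\bar P=0$ with $(2-y_3)_+^2\chi^2$. Since $\bar P$ is semidefinite, $|\bar P_{3i}|\le C\bar P_{33}^{1/2}$. Young's inequality then yields
\[
\int_{\{y_3<2\}}\chi^2\bar P_{33}\le C\int_{\R^2}\big(|\nabla\chi|^2+|D^2(\chi^2)|\big).
\]
In the plane the right-hand side is bounded independently of $r$. We let $r\to\infty$.

\emph{Step 3: conclusion.} We claim that $\partial O\cap\{y_3\le1\}$ is bounded. If not, translate $\nu$ horizontally along an unbounded sequence of points of this set, and pass to the limit. The limit satisfies \eqref{half}, and $\bar P_{33}=0$ on $\{y_3<2\}$ by Step 2. By \eqref{density} it also satisfies $\fint_{B_1(te_3)}\mu\ge\eps^2$ for some $t\in[0,1]$. This contradicts Step 1 and proves the claim.

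Consequently, a vertical half-line in $\{y_3\le1\}$ that is far enough from the origin meets $O$ and misses $\partial O$, so it lies in $O$. Thus $\bar P$ has bounded support in $\{y_3\le1\}$, and we may test $\dv\dv\bar P=0$ with $(1-y_3)_+^2$. We get $\bar P_{33}=0$ on $\{y_3<1\}$, and Step 1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $X$ be the solution given by Proposition \ref{p:red}(i). It takes values in $K'$ for a suitable $\Gamma$. Fix $y_0\in\Omega$ and let $p_0=\lim_{r\to0}\essinf_{B_r(y_0)}p$. There are Lebesgue points $y_k\to y_0$ of $X$ such that $X(y_k)$ converges to a state $X_0=(E_0,p_0)\in K'$. Choose $R_k\to0$ with $R_k>2|y_k-y_0|$, and set
\[
\phi_k(r)=\fint_{B_r(y_k)}|X-X_0|^2.
\]
We have $p\ge p_0-o(1)$ on $B_{2R_k}(y_k)$. If $\phi_k(R_k)\le\eps^2$ for infinitely many $k$, Proposition \ref{p:eps} shows that $X$ is smooth near $y_0$.

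Otherwise, since $\phi_k(0+)\to0$, for large $k$ there is $r_k\in(0,R_k)$ with $\phi_k(r_k)=\eps^2$. A subsequence of the solutions $X_k(y)=X(y_k+r_ky)$ generates an element of $\mathcal Y(B_2)$ with $\fint_{B_1}\mu=\eps^2$. By Proposition \ref{p:eps}, we may assume that $X_k$ converges uniformly on $B_{1/2}$ to a smooth solution. This limit satisfies $p\ge p_0$ and takes the value $X_0$ at the origin. By Lemma \ref{l:min} it equals $X_0$ on $B_{1/2}$. Lemma \ref{l:uc} then gives $\mu=0$ in $B_2$, a contradiction.

Hence $u$ is smooth in $\Omega$. If $h=0$, it is harmonic by \eqref{ELw}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{Ball77} J.~M. Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Ration. Mech. Anal. \textbf{63} (1977), 337--403.

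\bibitem{Ball02} J.~M. Ball, \emph{Some open problems in elasticity}, in: Geometry, Mechanics, and Dynamics, Springer, 2002, 3--59.

\bibitem{BOP} P.~Bauman, N.~C. Owen and D.~Phillips, \emph{Maximum principles and a priori estimates for a class of problems from nonlinear elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{8} (1991), 119--157.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{37} (1984), 369--402.

\bibitem{DDKT} C.~De~Lellis, G.~De~Philippis, B.~Kirchheim and R.~Tione, \emph{Geometric measure theory and differential inclusions}, Ann. Fac. Sci. Toulouse Math. \textbf{30} (2021), 899--960.

\bibitem{DRT} A.~De~Rosa and R.~Tione, \emph{Regularity for graphs with bounded anisotropic mean curvature}, Invent. Math. \textbf{230} (2022), 463--507.

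\bibitem{Ev} L.~C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{95} (1986), 227--252.

\bibitem{FS} E.~B. Fabes and D.~W. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984), 997--1016.

\bibitem{GRS} A.~Guerra, B.~Rai\c t\u a and M.~Schrecker, \emph{Compensation phenomena for concentration effects via nonlinear elliptic estimates}, Ars Inveniendi Analytica (2024).

\bibitem{GT24} A.~Guerra and R.~Tione, \emph{Regularity and compactness for critical points of degenerate polyconvex energies}, arXiv:2401.16315.

\bibitem{GT26} A.~Guerra and R.~Tione, \emph{Stationary points of conformally invariant polyconvex energies}, arXiv:2606.10586.

\bibitem{Ham} C.~Hamburger, \emph{Quasimonotonicity, regularity and duality for nonlinear systems of partial differential equations}, Ann. Mat. Pura Appl. \textbf{169} (1995), 321--354.

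\bibitem{HMT} J.~Hirsch, C.~Mooney and R.~Tione, \emph{On the Lawson--Osserman conjecture}, arXiv:2308.04997.

\bibitem{IKO} T.~Iwaniec, L.~V. Kovalev and J.~Onninen, \emph{Hopf differentials and smoothing Sobolev homeomorphisms}, Int. Math. Res. Not. (2012), 3256--3277.

\bibitem{JT} C.~J.~P. Johansson and R.~Tione, \emph{$T_5$ configurations and hyperbolic systems}, Commun. Contemp. Math., doi:10.1142/S021919972250081X.

\bibitem{KMS} B.~Kirchheim, S.~M\"uller and V.~\v Sver\'ak, \emph{Studying nonlinear PDE by geometry in matrix space}, in: Geometric Analysis and Nonlinear Partial Differential Equations, Springer, 2003, 347--395.

\bibitem{Kr} S.~G. Krupa, \emph{The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture}, arXiv:2609.09353.

\bibitem{MV} O.~Martio and J.~V\"ais\"al\"a, \emph{Elliptic equations and maps of bounded length distortion}, Math. Ann. \textbf{282} (1988), 423--443.

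\bibitem{MaS} K.~Mazowiecka and A.~Schikorra, \emph{A short note on nowhere smooth critical points of polyconvex functionals in arbitrary dimension}, arXiv:2405.17084.

\bibitem{MS} S.~M\"uller and V.~\v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\bibitem{Ric} S.~Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

\bibitem{SS} G.~Seregin and V.~\v Sver\'ak, \emph{Navier--Stokes equations with lower bounds on the pressure}, Arch. Ration. Mech. Anal. \textbf{163} (2002), 65--86.

\bibitem{Ser} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{Sz} L.~Sz\'ekelyhidi, \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 133--152.

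\end{thebibliography}

\end{document}
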